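\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\B{\mathcal{B}}
\def\F{\mathcal{F}}
\def\G{\mathcal{G}}
\def\K{\mathcal{K}}
\def\P{\mathcal{P}}
\def\S{\mathcal{S}}
\def\EE{\mathbb{E}}
\def\HH{\mathbb{H}}
\def\PP{\mathbb{P}}
\def\RR{\mathbb{R}}
\let\eps=\varepsilon
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Smooth density of states on the Bethe lattice]{Linear response and smoothness of the density of states on the Bethe lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

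\begin{abstract}
Can the density of states of the Anderson model be singular at a mobility edge? We show that on the regular tree of degree $K+1\ge3$ it has no singularity at all. If the single-site law has moments of all orders and its Fourier transform tends to zero, then the density of states is a $C^\infty$ function of the energy and the coupling, \emph{at every energy and every positive coupling}. This includes the uniform law and answers, for the Bethe lattice, a question of Simon. For Gaussian potentials the density of states is real analytic. The proof views the law of the Green function as the stationary measure of iid M\"obius maps and computes its linear response. The main step is a bound, valid in every spectral phase, on the spectral radius of the averaged transfer operator.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The density of states is the most basic averaged quantity of a random Schr\"odinger operator. It has long been expected not to register the transition between localised and extended states \cite{ET,We}. In his list of problems of 1984, Simon asked whether the integrated density of states of the Anderson model is $C^\infty$ at all couplings, and hence smooth through the mobility edge \cite[Problem 12C]{Si}. The question was posed on $\mathbb Z^d$. It is equally natural on the Bethe lattice, where the transition was predicted by Abou-Chacra, Anderson and Thouless \cite{AAT} and where both phases are known to occur \cite{AM,Kl,AW}. For large degree and a class of unbounded potentials, the mobility edges of the tree were located by Aggarwal and Lopatto \cite{AL}.

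\bigskip

Wegner \cite{We} showed that a bounded single-site density gives a bounded density of states. Smoothness was obtained on $\mathbb Z$ by Simon and Taylor \cite{ST} and by Campanino and Klein \cite{CK}, and in higher dimension at large disorder or in the localised regime \cite{CFS,BCKP,DKM}. On the tree, the closest result to ours is due to Acosta and Klein \cite{AK}, who proved analyticity for laws sufficiently close to the Cauchy law. Klein \cite{Kl} proved continuity of the averaged Green function at weak disorder inside the spectrum of the free operator. More recently, Drogin and Smart \cite{DS} proved continuity of the Lyapunov exponent as the disorder vanishes.

\bigskip

Each of these results on the tree either perturbs a solvable case or relies on localisation. For the uniform or the Gaussian law we know of no result that gives even one derivative of the density of states at all energies and couplings. In this paper we obtain all derivatives, jointly in the energy and the coupling, for every degree at least three. The result covers every absolutely continuous law with finite moments of all orders, as well as some singular laws. If the Fourier transform of the law decays exponentially, we obtain analyticity in the energy. The same conclusions hold for the Lyapunov exponent. Our argument uses the recursive structure of the tree and does not apply to $\mathbb Z^d$.

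\bigskip

The approach comes from the work of Bahsoun, Ruziboev and Saussol \cite{BRS} on random compositions of maps, including random continued fractions. They let the perturbation act on the \emph{law} $\PP$ of the maps and study the averaged transfer operator $L_\PP$. If this operator has a uniform spectral gap, and if the law can be differentiated against the stationary density $f$, then the response is $(I-L_\PP)^{-1}\partial L_\PP f$. Along a ray of the tree the Green function is a random continued fraction, and the energy and the coupling enter through the law of its coefficients. The new difficulty is that this law also depends on the stationary measure, through the $K-1$ side branches.\footnote{Response with such feedback has been studied for weakly coupled maps in \cite{SeT}. Here the feedback is not small.} The operator to invert becomes $I-KL_\PP$, so a spectral gap of unspecified size is of no use: we need the spectral radius on measures of zero mass to be less than $1/K$.

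We derive this bound from the Ward identity together with a cancellation of phases. The use of the imaginary part of a self-consistent equation to control its linearisation is familiar from the work of Ajanki, Erd\H os and Kr\"uger \cite{AEK} on random matrices. The Hankel transform form of the recursion is taken from \cite{CK,AK,Kl}.

\bigskip

Section \ref{sec:system} introduces the model and the associated random maps. It contains our main result, Theorem \ref{thm:dos}, and the response theorem behind it, Theorem \ref{thm:LR}. Section \ref{sec:gap} proves the bound on the spectral radius. In Section \ref{sec:formulae} we derive explicit formulae and deduce Theorem \ref{thm:dos}. Section \ref{sec:app} treats uniform, Gaussian and singular potentials. The appendix, Section \ref{sec:appendix}, collects facts about the Hankel transform and proves an a priori estimate for the stationary measures.

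\section{Random M\"obius maps associated with the Anderson model}\label{sec:system}

\subsection{A class of random potentials}
Fix $K\ge2$ and a vertex $o$ of the tree in which every vertex has $K+1$ neighbours. Let $A$ be the adjacency operator, and let $(V_x)$ be iid real random variables with law $\mu$. For $\lambda>0$ consider the self-adjoint operator $H=A+\lambda V$. Let $\HH$ be the open upper half-plane. The parameter $p=(z,\lambda)$ ranges over
\[
\P=\HH\times(0,\infty)\qquad\text{or}\qquad \overline\P=\overline\HH\times(0,\infty),\quad \overline\HH=\HH\cup\RR .
\]
For $p\in\P$ put $G(x,y)=\langle\delta_x,(H-z)^{-1}\delta_y\rangle$ and $\G(p)=\EE G(o,o)$. The \emph{density of states measure} is the averaged spectral measure of $\delta_o$, and $\G(\cdot,\lambda)$ is its Stieltjes transform. Let $\Gamma$ be the Green function at the root of the tree in which every vertex has $K$ children. The \emph{Lyapunov exponent} is $\Lambda(p)=-\EE\log|\Gamma|$.

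Our hypotheses concern the function $h(t)=\int e^{-itv}d\mu(v)$, $t\ge0$.
\begin{itemize}
\item[(A)] $h$ is $C^\infty$ on $[0,\infty)$, each of its derivatives is bounded, and $h(t)\to0$ as $t\to\infty$.
\item[(B)] There are $a,C>0$ such that $|h(t)|\le Ce^{-at}$.
\end{itemize}
Condition (A) is assumed throughout. By the Riemann--Lebesgue lemma it holds for every absolutely continuous law with finite moments of all orders. It implies that $\mu$ has no atoms, by Wiener's lemma. It also implies that all derivatives of $h$ tend to zero, by Landau's inequality $\|f'\|_\infty^2\le4\|f\|_\infty\|f''\|_\infty$ on half-lines.

\begin{theorem}\label{thm:dos}
Let $K\ge2$ and assume (A).
\begin{enumerate}
\item $\G$ and $\Lambda$ extend to $C^\infty$ functions on $\overline\P$. In particular the density of states measure has a density $\rho(E,\lambda)$, and $\rho\in C^\infty(\RR\times(0,\infty))$.
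\item $\rho(E,\lambda)>0$ whenever $\dist(E,\lambda\supp\mu)<2\sqrt K$.
\item If (B) also holds, then $\rho(\cdot,\lambda)$ and $\Lambda(\cdot,\lambda)$ are real analytic on $\RR$ for every $\lambda>0$.
\end{enumerate}
\end{theorem}

\begin{remark}
The value $\lambda=0$ has to be excluded, since the density of states of $A$ has square root singularities at $\pm2\sqrt K$. The theorem shows that an arbitrarily weak potential removes them.
\end{remark}

\subsection{The stationary measure and its Fourier transform}
Let $p\in\P$. Let $V\sim\mu$ and $\Gamma_1,\Gamma_2,\dots$ be independent, each $\Gamma_i$ having the law of $\Gamma$. Set
\begin{equation}\label{eq:YW}
Y=z-\lambda V+\sum_{i=2}^K\Gamma_i,\qquad W=\Gamma_1+Y .
\end{equation}
The Schur complement formula gives the equalities in law
\begin{equation}\label{eq:rec}
\Gamma=-\frac1W,\qquad G(o,o)=-\frac1{W+\Gamma_{K+1}} .
\end{equation}
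Thus the law of $\Gamma$ is stationary for the iid composition of the maps $w\mapsto-1/(w+Y)$ of $\HH$. We work with the Fourier transforms, for $t\ge0$,
\[
\zeta_p(t)=\EE e^{it\Gamma},\qquad B_p(t)=e^{izt}h(\lambda t),\qquad M_p(t)=\EE e^{itY}=B_p(t)\zeta_p(t)^{K-1}.
\]

Let $\S$ be the Fr\'echet space of smooth functions on $[0,\infty)$ that decay rapidly together with all their derivatives. Let $\S_0=\{f\in\S:f(0)=0\}$. Define
\[
\F f(t)=\int_0^\infty J_0(2\sqrt{st})f(s)\,ds,\qquad Tf=-\F(f'),
\]
where $J_0$ is the Bessel function. We recall in Subsection \ref{ss:hankel} that $\F$ and $T$ act continuously on $\S$ and that, for $w\in\HH$,
\begin{equation}\label{eq:T}
Tf(0)=f(0),\qquad (Tf)'=-\F f,\qquad \F(e^{iw\,\cdot})(t)=\frac iw e^{-it/w}.
\end{equation}
Suppose that $X$ is a random variable with $\Im X\ge\eta>0$ and that $f(t)=\EE e^{itX}$ belongs to $\S$. Then \eqref{eq:T} and Fubini's theorem give
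\begin{equation}\label{eq:inv}
Tf(t)=\EE e^{-it/X},
\end{equation}
since the two sides have the same derivative and both equal $1$ at $t=0$. As $|\Gamma|\le1/\Im z$, the derivatives of $\zeta_p$ are bounded, so $\EE e^{itW}=B_p\zeta_p^K$ belongs to $\S$. Hence $\zeta_p\in\S$ and
\begin{equation}\label{eq:fix}
\zeta_p=T(B_p\zeta_p^K)=T(M_p\zeta_p).
\end{equation}

By \eqref{eq:inv}, $f\mapsto T(M_pf)$ is the averaged transfer operator of our random maps, written in Fourier variables. Measures of zero mass correspond to $f(0)=0$. Accordingly, we use the Banach space
\[
\B=\{\phi\in C^1[0,\infty):\ \phi(0)=0,\ \phi'(t)\to0\text{ as }t\to\infty\},\qquad\|\phi\|_\B=\sup|\phi'| .
\]
For $M\in\S$ and $\phi\in\B$ define $L_M\phi$ by
\[
L_M\phi(0)=0,\qquad (L_M\phi)'=-\F(M\phi).
\]
For $\phi\in\S_0$ this is $T(M\phi)$. We write $L_p=L_{M_p}$. The following properties are verified in Subsection \ref{ss:hankel}.

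\begin{lemma}\label{lem:L}
$L_M$ is a compact operator on $\B$, of norm at most $\int_0^\infty s|M(s)|ds$. The trilinear map $(M,\tilde M,\phi)\mapsto L_{\tilde M}L_M\phi$ is continuous from $\S\times\S\times\B$ to $\S_0$.
\end{lemma}

\subsection{Response to the energy and the coupling}
Two facts are needed as $z$ approaches the real axis. The first is proved in Subsection \ref{ss:apriori} and the second in Section \ref{sec:gap}.

\begin{proposition}\label{prop:compact}
For every $R>1$, the set of all $\zeta_p$ with $p\in\P$, $|z|\le R$ and $R^{-1}\le\lambda\le R$ is relatively compact in $\S$.
\end{proposition}

\begin{proposition}\label{prop:gap}
Let $p_0=(z_0,\lambda)\in\overline\P$ and $p_n=(z_0+i\eta_n,\lambda)$ with $\eta_n\downarrow0$. Suppose that $\zeta_{p_n}\to\zeta_*$ in $\S$, and put $M_*=B_{p_0}\zeta_*^{K-1}$. Then the spectral radius of $L_{M_*}$ on $\B$ is strictly less than $1/K$.
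\end{proposition}

A map from $\overline\P$ to $\S$ is called $C^k$ if its partial derivatives up to order $k$ exist and are continuous in the topology of $\S$. Derivatives in $\Im z$ are one-sided on the boundary. By (A), every derivative of $B_p(t)$ in $(p,t)$ grows at most polynomially in $t$, locally uniformly on $\overline\P$. Multiplication by $B_p$, or by any of its derivatives, therefore preserves $C^k$ maps.

\begin{theorem}\label{thm:LR}
Under assumption (A), $p\mapsto\zeta_p$ extends to a $C^\infty$ map from $\overline\P$ to $\S$. For every $p\in\overline\P$ the spectral radius of $L_p$ on $\B$ is less than $1/K$, and
\begin{equation}\label{eq:LR}
\partial\zeta_p=(I-KL_p)^{-1}\,T\big((\partial B_p)\zeta_p^K\big),
\end{equation}
where $\partial$ is the derivative in $\Re z$, $\Im z$ or $\lambda$.
\end{theorem}

\begin{proof}
Let $\zeta,\tilde\zeta\in\S$ solve $\zeta=T(B_p\zeta^K)$ and $\tilde\zeta=T(B_{\tilde p}\tilde\zeta^K)$, with $\zeta(0)=\tilde\zeta(0)=1$. Subtraction gives
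\begin{equation}\label{eq:diff}
(I-KL_M)(\zeta-\tilde\zeta)=T\big((B_p-B_{\tilde p})\tilde\zeta^K\big),\qquad M=\frac{B_p}K\sum_{j=0}^{K-1}\zeta^j\tilde\zeta^{K-1-j}.
\end{equation}
By Lemma \ref{lem:cont} below, $\zeta_p$ extends continuously to $\overline\P$. The extension solves \eqref{eq:fix}, and Proposition \ref{prop:gap} gives the bound on the spectral radius.

Apply \eqref{eq:diff} to $\zeta_p$ and $\zeta_{\tilde p}$, divide by the increment of the parameter, and let $\tilde p\to p$ along a coordinate direction. Then $M\to M_p$ in $\S$, and the right side tends to $T((\partial B_p)\zeta_p^K)$ in $\S_0$. Lemma \ref{lem:res} below yields \eqref{eq:LR} and shows that $\zeta_p$ is $C^1$. If $\zeta_p$ is $C^k$, then so is the right side of \eqref{eq:LR}, by the same lemma. Thus $\zeta_p$ is $C^{k+1}$, and induction completes the proof.
\end{proof}

\begin{lemma}\label{lem:cont}
The map $p\mapsto\zeta_p\in\S$ has a continuous extension to $\overline\P$.
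\end{lemma}

\begin{proof}
Fix $p_0\in\overline\P$. Let $\K$ be the closure in $\S$ of the set of $\zeta_p$ with $p\in\P$ near $p_0$. It is compact by Proposition \ref{prop:compact}, so the continuous metric $\|\zeta-\tilde\zeta\|_\B$ induces its topology. The map $p\mapsto\zeta_p(t)$ is continuous on $\P$ for each $t$. By compactness, $p\mapsto\zeta_p$ is therefore continuous on $\P$ with values in $\S$.

Choose $p_n$ and $\zeta_*$ as in Proposition \ref{prop:gap}. Then $\zeta_*=T(B_{p_0}\zeta_*^K)$, and $I-KL_{M_*}$ is invertible. By Lemma \ref{lem:L} there is $\delta>0$ such that the operator $I-KL_M$ in \eqref{eq:diff} has a uniformly bounded inverse whenever $p,\tilde p$ are within $\delta$ of $p_0$ and $\zeta,\tilde\zeta\in\K$ are within $\delta$ of $\zeta_*$. The $\B$-norm of the right side of \eqref{eq:diff} is at most $\int|B_p-B_{\tilde p}||\tilde\zeta|^K\le C|p-\tilde p|$. So any two such solutions satisfy
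\begin{equation}\label{eq:lip}
\|\zeta-\tilde\zeta\|_\B\le C_1|p-\tilde p| .
\end{equation}
Let $U$ be a small ball about $p_0$, of radius less than $\min\{\delta,\delta/(2C_1)\}$. Taking $\tilde\zeta=\zeta_*$ in \eqref{eq:lip}, we see that the continuous function $p\mapsto\|\zeta_p-\zeta_*\|_\B$ takes no value in $(\delta/2,\delta]$ on the connected set $U\cap\P$. It tends to zero along $p_n$, so it is at most $\delta/2$ throughout $U\cap\P$. Hence \eqref{eq:lip} holds for all pairs $\zeta_p,\zeta_{\tilde p}$ with $p,\tilde p\in U\cap\P$, and the map extends continuously to $U\cap\overline\P$.
\end{proof}

\begin{lemma}\label{lem:res}
Let $\mathcal N\subset\S$ be the open set of those $M$ for which $I-KL_M$ is invertible on $\B$. The map $(M,g)\mapsto\phi=(I-KL_M)^{-1}g$ is continuous from $\mathcal N\times\S_0$ to $\S_0$, and it takes $C^k$ families to $C^k$ families.
\end{lemma}

\begin{proof}
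Both assertions hold with $\B$ as the target space, since $M\mapsto L_M$ is linear and continuous in operator norm. Now write $\phi=g+KT(Mg)+K^2L_M^2\phi$ and use Lemma \ref{lem:L}.
\end{proof}

\section{The spectral radius of the averaged transfer operator}\label{sec:gap}

In this section we keep the notation of Proposition \ref{prop:gap}. We write $\PP_n$ and $\EE_n$ for probability and expectation when the variables in \eqref{eq:YW} are taken at $p_n$, and we set $\Gamma=-1/W$.

\subsection{The limiting random system}
\begin{lemma}\label{lem:limit}
Along a subsequence, the law of $\Gamma$ under $\PP_n$ converges to a probability measure on $\overline\HH$. Under $\PP_*$, let the $\Gamma_i$ have this law, and define $Y,W$ by \eqref{eq:YW} with $z=z_0$. Then $\Gamma=-1/W$ has the same law, $\EE_*e^{it\Gamma}=\zeta_*(t)$ and $\EE_*e^{itY}=M_*(t)$. If $z_0=E$ is real, then the following also hold.
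\begin{enumerate}
\item If $\dist(E,\lambda\supp\mu)\ge2\sqrt K$, then $|\Gamma|\le K^{-1/2}$ $\PP_*$-almost surely.
\item If $\dist(E,\lambda\supp\mu)<2\sqrt K$ and $\Gamma$ is $\PP_*$-almost surely real, then the support of its law is $\RR$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $|1-\zeta_{p_n}(t)|\le Ct$ uniformly in $n$. For $w\in\overline\HH$, the mean of $e^{itw}$ over $t\in[0,\delta]$ has modulus at most $\min\{1,2/(\delta|w|)\}$. Therefore
\[
\tfrac12\PP_n(|\Gamma|\ge4/\delta)\le\frac1\delta\int_0^\delta(1-\Re\zeta_{p_n}(t))\,dt\le C\delta ,
\]
and the laws are tight. The first assertions follow by passing to the limit, since $w\mapsto-1/w$ is continuous on the Riemann sphere.

For (1), note that $|E+i\eta_n-\lambda V|\ge2\sqrt K$. If all $|\Gamma_i|\le K^{-1/2}$, then $|W|\ge\sqrt K$. By induction on the depth, the Green function of every truncation of the rooted tree at $p_n$ has modulus at most $K^{-1/2}$. These Green functions converge to $\Gamma$ by strong resolvent convergence. Now let $n\to\infty$.

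For (2), let $\bar S$ be the closure of the support in the circle $\RR\cup\{\infty\}$. Taking all the $\Gamma_i$ near the same point, we see that $\bar S$ is forward invariant under $x\mapsto-1/(b+Kx)$ for every $b\in E-\lambda\supp\mu$. If $b=2\sqrt K\cos\vartheta$ with $0<\vartheta<\pi$, this map is conjugate to a rotation through $2\vartheta$. Since $\mu$ has no atoms, uncountably many values of $b$ are of this form, so we may take $\vartheta/\pi$ irrational. Then all forward orbits are dense, and $\bar S$ is the whole circle.
\end{proof}

\subsection{Eigenfunctions and the Ward identity}
Suppose that $L_{M_*}\phi=\kappa\phi$, with $\phi\in\B$ and $|\kappa|\ge1/K$. By Lemma \ref{lem:L}, $\phi\in\S_0$. For $f\in\S_0$ put
\[
\hat f(w)=\int_0^\infty f(t)e^{itw}dt,\qquad w\in\overline\HH .
\]
This function is bounded and Lipschitz on $\overline\HH$, and holomorphic in $\HH$. Since $f(0)=0$, two integrations by parts give
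\begin{equation}\label{eq:decay}
|\hat f(w)|\le q(f)\,|w+i|^{-2}
\end{equation}
for some continuous seminorm $q$ on $\S$. By \eqref{eq:T} and the symmetry of the kernel of $\F$,
\[
\widehat{Tf}(w)=-\frac iw\int_0^\infty f'(s)e^{-is/w}ds=w^{-2}\hat f(-1/w).
\]
Set $v=\hat\phi$ and $u=\widehat{M_*\phi}$. Since $T(M_*\phi)=\kappa\phi$, we obtain
\begin{equation}\label{eq:uv}
u(w)=\EE_*v(w+Y),\qquad \kappa\, v(w)=w^{-2}u(-1/w)\quad(w\ne0).
\end{equation}

\begin{lemma}\label{lem:phase}
There is $w_0\in\overline\HH$ such that $\EE_*|v(w_0+Y)|=|\EE_*v(w_0+Y)|$.
\end{lemma}

\begin{proof}
We have $\Im\Gamma=\Im W/|W|^2$ and $\Im W\ge\sum_{i=1}^K\Im\Gamma_i$; this is the Ward identity in the form we need. By \eqref{eq:uv} and the exchangeability of $\Gamma_1,\dots,\Gamma_K$,
\begin{equation}\label{eq:ward}
\begin{split}
\EE_n\big[|u(\Gamma)|\Im\Gamma\big]&=|\kappa|\,\EE_n\big[|v(W)|\Im W\big]\\
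&\ge K|\kappa|\,\EE_n\big[|v(W)|\Im\Gamma_1\big]\ \ge\ \EE_n\big[|v(\Gamma_1+Y)|\Im\Gamma_1\big].
\end{split}
\end{equation}
All terms are finite by \eqref{eq:decay}. Define
\[
u_n(w)=\EE_nv(w+Y),\qquad d_n(w)=\EE_n|v(w+Y)|-|u_n(w)|\ge0,
\]
and let
\[
Z_n=\EE_n\frac{\Im\Gamma}{|\Gamma+i|^2}>0 .
\]
Since $u_n=\widehat{M_{p_n}\phi}$ and $M_{p_n}\to M_*$ in $\S$, \eqref{eq:decay} gives $|u_n(w)-u(w)|\le\eps_n|w+i|^{-2}$ with $\eps_n\to0$. The variable $\Gamma_1$ is independent of $Y$ and has the law of $\Gamma$. Thus the last term of \eqref{eq:ward} equals $\EE_n[(|u_n(\Gamma)|+d_n(\Gamma))\Im\Gamma]$, and
\begin{equation}\label{eq:defect}
\EE_n\big[d_n(\Gamma)\Im\Gamma\big]\le\eps_nZ_n .
\end{equation}

The number $Z_n$ may tend to zero. What matters is that a fixed proportion of it comes from a bounded set. By tightness, choose $R\ge1$ with $\PP_n(|Y|\le R)\ge1/2$ for all $n$. If $|\Gamma_1|>2R$ and $|Y|\le R$, then $1\le|W|\le2|\Gamma_1|$. On this event $|\Gamma|\le1$ and $\Im\Gamma\ge\Im\Gamma_1/(4|\Gamma_1+i|^2)$. Hence
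\[
\EE_n\big[\Im\Gamma;\ |\Gamma|\le2R\big]\ge\frac18\,\EE_n\Big[\frac{\Im\Gamma}{|\Gamma+i|^2};\ |\Gamma|>2R\Big].
\]
As $|w+i|\ge1$ on $\overline\HH$, it follows that $Z_n\le9\,\EE_n[\Im\Gamma;|\Gamma|\le2R]$. Together with \eqref{eq:defect} this gives
\[
\min\{d_n(w):w\in\overline\HH,\ |w|\le2R\}\le9\eps_n .
\]
Since $v$ is bounded and Lipschitz and $Y$ converges in law, $d_n$ converges uniformly to the continuous function $\EE_*|v(w+Y)|-|\EE_*v(w+Y)|$. This function therefore has a zero.
\end{proof}

\subsection{Proof of Proposition \ref{prop:gap}}
Since $L_{M_*}$ is compact, it is enough to show that $\phi=0$.

\medskip
\noindent{\bf Case 1: $\Im z_0>0$, or $z_0=E$ is real and $\dist(E,\lambda\supp\mu)<2\sqrt K$.}
Lemma \ref{lem:phase} is a case of equality in the triangle inequality. After multiplying $\phi$ by a constant of modulus one, we may therefore assume that $v(w_0+Y)$ is $\PP_*$-almost surely real. Let $S$ be the support of the limiting law of $\Gamma$. By continuity, $v$ is real on each of the sets
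\[
I_\gamma=w_0+z_0+(K-1)\gamma-\lambda\supp\mu,\qquad\gamma\in S .
\]
Each $I_\gamma$ lies in a horizontal line and has no isolated points. If one of these lines lies in $\HH$, then $\Im v$ is real analytic on it, and so vanishes on the whole line. Otherwise $w_0$ and $z_0$ are real and, since $K\ge2$, $S\subset\RR$. Then $S=\RR$ by Lemma \ref{lem:limit}(2), and the sets $I_\gamma$ cover $\RR$.

In both situations there is $y\ge0$ such that $x\mapsto v(x+iy)$ is real on $\RR$. This function is the Fourier transform of $f(t)=\phi(t)e^{-yt}1_{\{t\ge0\}}$. Hence $f(-t)=\overline{f(t)}$, which forces $\phi=0$.

\medskip
\noindent{\bf Case 2: $z_0=E$ is real and $\dist(E,\lambda\supp\mu)\ge2\sqrt K$.}
Let $D=\{w\in\overline\HH:|w|\le K^{-1/2}\}$. For $w\in D$, Lemma \ref{lem:limit}(1) gives
\[
|w+Y|\ge|E-\lambda V|-\sqrt K\ge\sqrt K .
\]
Thus $-1/(w+Y)\in D$, and \eqref{eq:uv} implies
\[
\sup_D|u|\le K\,\EE\big[(|E-\lambda V|-\sqrt K)^{-2}\big]\,\sup_D|u| .
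\]
As $\mu$ has no atoms, $|E-\lambda V|>2\sqrt K$ almost surely, so the factor on the right is less than $1$. Therefore $u$ vanishes on $D$, and hence everywhere. By \eqref{eq:uv} we get $v=0$, and so $\phi=0$. \qed

\section{Explicit formulae for the density of states and its response}\label{sec:formulae}

\subsection{Proof of Theorem \ref{thm:dos}}
For $w\in\HH$ we have
\[
-\frac1w=i\int_0^\infty e^{itw}dt,\qquad \log|w|=\Re\int_0^\infty\frac{e^{-t}-e^{itw}}t\,dt .
\]
Insert these in \eqref{eq:rec}. Fubini's theorem applies because $\Im W\ge\Im z$ and $\EE\log(2+|W|)<\infty$; indeed $|1-h(t)|\le Ct$ gives $\PP(|V|>x)=O(1/x)$. We obtain, on $\P$,
\begin{equation}\label{eq:GL}
\G(p)=i\int_0^\infty B_p\zeta_p^{K+1}dt,\qquad
\Lambda(p)=\Re\int_0^\infty\frac{e^{-t}-B_p\zeta_p^K}{t}\,dt .
\end{equation}

(1) Integration is a continuous linear functional on $\S$, and $f\mapsto\int f(t)\,dt/t$ is one on $\S_0$. So Theorem \ref{thm:LR} shows that both expressions in \eqref{eq:GL} are $C^\infty$ on $\overline\P$. By Stieltjes inversion the density of states measure has the density
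\begin{equation}\label{eq:rho}
\rho(E,\lambda)=\frac1\pi\Re\int_0^\infty B_p\zeta_p^{K+1}dt,\qquad p=(E,\lambda).
\end{equation}

(2) Apply Lemma \ref{lem:limit} at $p=(E,\lambda)$ and let $X=W+\Gamma_{K+1}$. The integrand in \eqref{eq:rho} is $\EE_*e^{itX}$, so
\[
\pi\rho(E,\lambda)=\lim_{\eps\downarrow0}\EE_*\frac{\Im X+\eps}{|X+i\eps|^2}.
\]
If $\PP_*(\Im\Gamma>0)>0$, this is positive by Fatou's lemma. Otherwise $\Gamma$ is real and has an integrable characteristic function, hence a bounded continuous density $\nu$. By Lemma \ref{lem:limit}(2), $\nu$ is positive on a dense open set, so $\nu*\nu$ is positive everywhere. The density of $X$ is an average of translates of $\nu*\nu$, and by \eqref{eq:rho} its value at $0$ is $\rho(E,\lambda)$.

(3) Fix $\lambda$. For $\Im z>-a\lambda$ and $\phi\in\B$, define $\Phi(z,\phi)\in\B$ by
\[
\Phi(z,\phi)(0)=0,\qquad\Phi(z,\phi)'=-\F\big(B_{(z,\lambda)}(1+\phi)^K\big).
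\]
Here $B_{(z,\lambda)}$ decays exponentially by (B), and $|\phi(s)|\le s\|\phi\|_\B$. Moreover $\F$ is bounded from $L^1$ to the space of continuous functions vanishing at infinity. Thus $\Phi$ is holomorphic in $(z,\phi)$.

For $\Im z\ge0$, the function $\zeta_p-1$ is a fixed point of $\Phi(z,\cdot)$. It depends continuously on $z$, and the derivative of $\Phi$ in $\phi$ at this point is $KL_p$. By Theorem \ref{thm:LR} and the holomorphic implicit function theorem, $z\mapsto\zeta_p-1\in\B$ continues holomorphically to a neighbourhood of each real point. So do the two integrals in \eqref{eq:GL}, which proves (3). \qed

\subsection{The derivative in the energy}
The response can be written as a convergent sum over the tree.

\begin{corollary}\label{cor:formula}
Put $g_p=T(itB_p\zeta_p^K)\in\S_0$. For $p=(E,\lambda)$ with $E$ real,
\[
\partial_E\rho=\frac1\pi\Re\int_0^\infty B_p\zeta_p^K\Big(it\zeta_p+(K+1)\sum_{k\ge0}K^kL_p^kg_p\Big)dt .
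\]
Moreover, for every compact $Q\subset\overline\P$ there are $C>0$ and $\theta<1$ such that, for all $p\in Q\cap\P$ and all $x$ at distance $k\ge1$ from $o$,
\[
\big|\EE\big[G(o,x)^2\big]\big|\le C(\theta/K)^k .
\]
\end{corollary}

\begin{proof}
By Theorem \ref{thm:LR}, the norm continuity of $p\mapsto L_p$ and compactness, we have $\|(KL_p)^k\|\le C\theta^k$ on $Q$. The first formula then follows from \eqref{eq:LR} and \eqref{eq:rho}.

For the second, add a real number $s$ to the potential $\lambda V_x$. The derivative of $G(o,o)$ at $s=0$ is $-G(o,x)^2$. Root the tree at $o$. By \eqref{eq:inv}, the Fourier transform of the Green function of the subtree at $x$ becomes $T(e^{-ist}B_p\zeta_p^K)$, whose derivative at $s=0$ is $-g_p$. Each of the $k-1$ steps from $x$ to a neighbour of $o$ applies $L_p$ to this derivative. Therefore
\[
\EE\big[G(o,x)^2\big]=i\int_0^\infty B_p\zeta_p^K\,L_p^{k-1}g_p\,dt ,
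\]
and the bound follows.
\end{proof}

\begin{remark}
The bound depends on cancellation in the expectation. Indeed, $\sum_x\EE|G(o,x)|^2=\Im\G(p)/\Im z$, which diverges as $z\to E$ wherever $\rho(E,\lambda)>0$.
\end{remark}

\section{Applications}\label{sec:app}

\subsection{Uniformly distributed potentials}
\begin{example}
Let $\mu$ be the uniform law on $[-1,1]$, as in Anderson's original model.
\end{example}
Here $h(t)=\sin t/t$, so (A) holds. The density of states is $C^\infty$ on $\RR\times(0,\infty)$ and positive for $|E|<\lambda+2\sqrt K$. The operator has absolutely continuous spectrum for small $\lambda$ \cite{Kl,AW} and pure point spectrum for large $\lambda$ \cite{AM}. Thus $\rho$ is smooth along every smooth path in the $(E,\lambda)$ half-plane that joins the two phases.

\subsection{Gaussian potentials}
\begin{example}
Let $\mu$ be the standard normal law.
\end{example}
Here $h(t)=e^{-t^2/2}$, so (A) and (B) hold. Moreover $B_p(t)=\exp(izt-\lambda^2t^2/2)$ is holomorphic in $\lambda$, and keeps its Gaussian decay, near each positive value of $\lambda$. The proof of Theorem \ref{thm:dos}(3) therefore applies with $(z,\lambda)$ as the parameter. We conclude that $\rho$ and $\Lambda$ are jointly real analytic on $\RR\times(0,\infty)$, and that $\rho$ is positive everywhere.

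\subsection{A singular potential}
\begin{example}
Let $\mu$ be the law of $\sum_{k\ge0}\pm(2/5)^k$, with independent fair signs.
\end{example}
This law is carried by a Cantor set of Lebesgue measure zero. Salem's theorem \cite{Sa} states that, for $0<r<1/2$, the product $\prod_k\cos(r^kt)$ tends to zero as $t\to\infty$ if and only if $1/r$ is not a Pisot number. Since $5/2$ is not an algebraic integer, (A) holds. The density of states therefore exists and is $C^\infty$, although the potential has no density.

\section{Appendix}\label{sec:appendix}

\subsection{The Hankel transform and the proof of Lemma \ref{lem:L}}\label{ss:hankel}
Identify a function $f$ on $[0,\infty)$ with the radial function $y\mapsto f(|y|^2)$ on $\RR^2$. By Whitney's theorem on even functions \cite{Wh} and the open mapping theorem, this identifies $\S$ topologically with the space of radial Schwartz functions. In polar coordinates one finds
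\[
\F f(|y|^2)=\frac1\pi\int_{\RR^2}e^{-2iy\cdot y'}f(|y'|^2)\,dy' .
\]
So $\F$ is a continuous involution of $\S$ and an isometry of $L^2(0,\infty)$. The last identity in \eqref{eq:T} is a Gaussian integral. The function $j(s)=J_0(2\sqrt s)$ satisfies $j(0)=1$ and $(sj')'=-j$. Hence $Tf(0)=-\int f'=f(0)$ and
\[
(Tf)'(t)=-\int_0^\infty s\,j'(st)f'(s)\,ds=-\int_0^\infty j(st)f(s)\,ds ,
\]
which completes the proof of \eqref{eq:T}.

We also have $|j^{(k)}|\le1$ for all $k\ge0$, and $j(s)\to0$ as $s\to\infty$. If $\|\phi\|_\B\le1$, then $|\phi(s)|\le s$, and so
\[
|(L_M\phi)'(t)|\le\int_0^\infty|j(st)|\,s|M(s)|\,ds,\qquad |(L_M\phi)^{(k)}(t)|\le\int_0^\infty s^{k}|M(s)|\,ds\quad(k\ge1).
\]
The first bound tends to zero as $t\to\infty$. The norm estimate follows, and so does compactness, by the Arzel\`a--Ascoli theorem. The second bound shows that $(M,\tilde M,\phi)\mapsto\tilde M\cdot L_M\phi$ is continuous with values in $\S_0$. Since $L_{\tilde M}L_M\phi=T(\tilde M\cdot L_M\phi)$, Lemma \ref{lem:L} is proved. \qed

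\subsection{Proof of Proposition \ref{prop:compact}}\label{ss:apriori}
We drop the index $p$. All constants are uniform over the parameters in the proposition. Let $\|\cdot\|$ be the norm of $L^2(0,\infty)$, and let $\|\cdot\|_{H^k}$ be the Sobolev norm of the associated radial function on $\RR^2$. Put $\omega=(1+t)^{1/2}=(1+|y|^2)^{1/2}$. Then $\|f\|_{H^k}$ is equivalent to $\|\omega^k\F f\|$. We use two standard inequalities on $\RR^2$:
\begin{gather}
\|fg\|_{H^k}\le C_k\big(\|f\|_\infty\|g\|_{H^k}+\|g\|_\infty\|f\|_{H^k}\big),\label{eq:moser}\\
\|\omega^l\partial_y^\alpha f\|_{L^2(\RR^2)}\le C_k\big(\|\omega^kf\|_{L^2(\RR^2)}+\|f\|_{H^k}\big)\qquad(l+|\alpha|\le k).\label{eq:shubin}
\end{gather}
The first is Moser's inequality \cite[Chapter 13]{Ta}. The second expresses the equivalence of the usual norms attached to the harmonic oscillator.

Let $F=B\zeta^K$ and $a_k=\|\omega^k\zeta\|$. Each $a_k$ is finite because $\zeta\in\S$. Primes denote derivatives in $t$. By \eqref{eq:fix} and \eqref{eq:T},
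\begin{equation}\label{eq:pair}
\zeta=-\F(F'),\qquad\zeta'=-\F F,\qquad F'=B'\zeta^K+KB\zeta^{K-1}\zeta' .
\end{equation}
By (A), each derivative $B^{(l)}(t)$ is bounded and tends to zero as $t\to\infty$, uniformly in the parameters. Since $|\zeta|\le1$, it follows that for every $\eps>0$
\begin{equation}\label{eq:small}
\big\|\omega^k(|B|+|B'|)\zeta\big\|\le\eps a_k+C_{\eps,k}.
\end{equation}

\medskip
\noindent{\bf Step 1: bounds on $a_0$ and $\zeta'$.}
By \eqref{eq:pair} and \eqref{eq:small}, $\|\zeta'\|=\|F\|\le\eps a_0+C_\eps$. As $|B|\le1$,
\[
a_0=\|F'\|\le\|B'\zeta\|+K\|\zeta'\|\le(K+1)(\eps a_0+C_\eps).
\]
Taking $\eps$ small gives $a_0\le C$. Since $K\ge2$, we also get $\|\zeta'\|_\infty\le\int|F|\le a_0^2\le C$.

\medskip
\noindent{\bf Step 2: from decay to smoothness.}
By Step 1, $|F|+|F'|\le C(|B|+|B'|)|\zeta|$. So \eqref{eq:pair} and \eqref{eq:small} give, for every $\eps>0$,
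\begin{equation}\label{eq:smooth}
\|\zeta\|_{H^k}+\|\zeta'\|_{H^k}\le\eps a_k+C_{\eps,k}.
\end{equation}

\medskip
\noindent{\bf Step 3: from smoothness to decay.}
Let $b$ be $B$ or $B'$, viewed as a function of $y$. The chain rule shows that $|\partial_y^\alpha b|\le\delta\,\omega^{|\alpha|}+C_{\delta,\alpha}$ for every $\delta>0$. By Leibniz's rule and \eqref{eq:shubin},
\[
\|bf\|_{H^k}\le C_k\delta\|\omega^kf\|+C_{\delta,k}\|f\|_{H^k}.
\]
Apply this to $f=\zeta^K$ and to $f=\zeta^{K-1}\zeta'$. By Step 1 and \eqref{eq:moser}, both functions satisfy $|f|\le C|\zeta|$ and $\|f\|_{H^k}\le C_k(\|\zeta\|_{H^k}+\|\zeta'\|_{H^k})$. Using \eqref{eq:pair} and \eqref{eq:smooth}, we obtain
\[
a_k\le C_k\|F'\|_{H^k}\le C_k'\delta\,a_k+C'_{\delta,k}(\eps a_k+C_{\eps,k}).
\]
Choose first $\delta$ and then $\eps$ so that the total coefficient of $a_k$ on the right is at most $1/2$. This bounds $a_k$, and then \eqref{eq:smooth} bounds $\|\zeta\|_{H^k}$.

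Since $k$ is arbitrary, \eqref{eq:shubin} and the Sobolev embedding show that the family is bounded in $\S$. Bounded subsets of $\S$ are relatively compact. \qed

\end{document}
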